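# Powers of 3 with few nonzero bits: a polynomial bound for every number of bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitrov and Howe found all powers of 3 with at most 22 nonzero bits. We treat an arbitrary number $n$ of bits. We prove that only $O_\varepsilon(n^{2+\varepsilon})$ powers of 3 have at most $n$ nonzero bits, where earlier methods give a superexponential bound. Only $O_\varepsilon(nX^\varepsilon)$ of these powers have exponent at most $X$, which is optimal up to the factor $X^\varepsilon$. Consequently $3^x$ has $x^{1-o(1)}$ nonzero bits for almost all $x$. We also double the leading constant in Stewart's lower bound, which holds for all large $x$. The same results hold for powers of 2 in base 3.

## 1. Introduction

Let $\nu_b(N)$ be the number of nonzero digits of $N$ in base $b$, and put
$$P(n)=\#\{x\ge0:\nu_2(3^x)\le n\},\qquad P(n,X)=\#\{0\le x\le X:\nu_2(3^x)\le n\}.$$
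The powers $3^x<2^n$ show that $P(n)\ge n/\log_23$. One expects $P(n)$ to have order $n$.

### Previous results

*Small $n$.* Dimitrov and Howe [DH] proved that $\nu_2(3^x)\le22$ exactly when $x\le25$, so that $P(22)=26$. They also proved that $1,4,256$ are the only powers of 2 that are sums of at most 25 distinct powers of 3. Erdős conjectured that this holds for any number of summands.

*General $n$.* Senge and Straus [SS] proved that $P(n)$ is finite. Stewart [St] proved that, for large $x$,
$$\nu_2(3^x)>\frac{\log x}{\log\log x+C}-1. \tag{1}$$
Bugeaud and Kaneko [BK] gave another proof with the same leading constant and extended it to $S$-units. As far as I know, (1) is still the best bound; see the recent account in [B2]. It gives $P(n)\le\exp((1+o(1))n\log n)$.

One can also count final digits, as Narkiewicz [N] did for Erdős's problem. (H. Yu [HY] recently improved Narkiewicz's bound, which concerns missing digits rather than the number of nonzero digits.) If $2^L>X\ge1$, the last $L+2$ bits of $3^x$ determine $x\le X$, so
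$$P(n,X)\le\sum_{j\le n}\binom{L+2}{j}.$$
This shows that $\nu_2(3^x)\gg\log x$ for almost all $x$. Together with (1), it gives
$$P(n)\le\exp\big((1+o(1))\,n\log\log n\big). \tag{2}$$
I know of no earlier polynomial bound for $P(n)$. I also know of no earlier bound $\nu_2(3^x)\ge x^c$ with $c>0$, even for infinitely many $x$.

### New results

**Main Theorem.** *Let $\varepsilon>0$.*

1. *For all $n\ge1$, we have $P(n)\ll_\varepsilon n^{2+\varepsilon}$.*
2. *For all $n,X\ge1$, we have $P(n,X)\ll_\varepsilon nX^\varepsilon$. In particular, for $0<\delta<1$,*
$$\nu_2(3^x)>x^{1-\delta}$$
*for all but $O_\varepsilon(X^{1-\delta+\varepsilon})$ of the exponents $x\le X$.*
3. *There is an effective constant $C$ such that, for all large $x$,*
$$\nu_2(3^x)\ge\frac{2\log x}{\log\log x+C}.$$

*The same statements hold with $\nu_3(2^x)$ in place of $\nu_2(3^x)$. In particular, only $O_\varepsilon(n^{2+\varepsilon})$ powers of 2 are sums of at most $n$ distinct powers of 3.*

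Part 1 replaces (2) by a polynomial bound. Part 2 is sharp up to $X^\varepsilon$, since $P(n,X)\gg n$ for $X\ge n$. As $\nu_2(3^x)\ll x$, it shows that $\log\nu_2(3^x)/\log x\to1$ along a set of density one. Part 3 improves (1).

We prove more general statements. Fix multiplicatively independent integers $a_1,\dots,a_s,b\ge2$, and let $\mathbb N=\{0,1,2,\dots\}$. For $v\in\mathbb Z^s$ write $a^v=\prod a_i^{v_i}$ and $|v|=\max|v_i|$. Distances in $\mathbb Z^s$ refer to this norm.

A *signed expansion* of a positive integer $N$ is a finite sum $N=\sum_{i\ge0}\omega_ib^i$ with integers $|\omega_i|\le b-1$. Let $w(N)$ be the least number of nonzero digits in a signed expansion of $N$. Thus $1\le w(N)\le\nu_b(N)$.

**Theorem 1.** *For every $\sigma>s+1$ there is $C=C(a,b,\sigma)$ such that, for every positive integer $u$,*
$$\sum_{x\in\mathbb N^s}w(ua^x)^{-\sigma}\le C.$$
*Hence at most $Cn^\sigma$ vectors $x$ satisfy $w(ua^x)\le n$.*

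**Theorem 2.** *For every $\varepsilon>0$ there is $C=C(a,b,\varepsilon)$ with the following property. If $u$ is a positive integer, $n\ge1$, and $I\subset\mathbb N^s$ is a product of $s$ intervals of $H$ consecutive integers, then*
$$\#\{x\in I:w(ua^x)\le n\}\le Cn^sH^\varepsilon.$$

**Theorem 3.** *Let $a,b\ge2$ be integers such that some prime divides $b$ but not $a$. There are effective constants $C$ and $x_0$, depending on $a,b$, such that*
$$w(a^x)\ge\frac{2\log x}{\log\log x+C}\qquad(x\ge x_0).$$

The Main Theorem follows on taking $s=u=1$ and $(a,b)=(3,2)$ or $(2,3)$. The decimal digits of $2^x$ are another special case. Since $(b-1)\sum\omega_ib^i=\sum(\omega_{i-1}-\omega_i)b^i$, Theorems 1 and 2 with $u=b-1$ also apply to the number of digit changes.

These results do not extend the explicit list of [DH] to $n=23$. The constants in Theorems 1 and 2 are ineffective as proved here. An effective polynomial bound, with a larger exponent, is given at the end of Section 4.

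### Method

Stewart's method examines one power at a time. We compare two. If $d=y-x>0$, the identity $3^d\cdot3^x=3^y$ links the two digit strings at distances of order $d$. We show that the nonzero digits of at least one string must spread out when they are viewed at a scale finer than $d$ (Section 3). These gains multiply from one scale to the next, and an induction on scales gives the counting theorems (Section 4).

The Subspace Theorem has been used before to exclude long runs or repetitions in the digits of a single power; see [DS] and [B2]. Lemma 6 below adapts Stewart's gap argument. Theorem 3 combines that argument with the $p$-adic one of [BK], applied at the other end of the expansion.

## 2. Diophantine tools

Unless stated otherwise, constants depend only on $a_1,\dots,a_s,b$.

For a nonzero rational number in lowest terms, put $h(m/m')=\log\max(|m|,|m'|)$. There is $\gamma>0$ such that
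$$h(a^vb^m)\ge\gamma\max(|v|,|m|)\qquad(v\in\mathbb Z^s,\ m\in\mathbb Z). \tag{3}$$
Indeed, $h(\rho)\ge\frac12\sum_p|\operatorname{ord}_p\rho|\log p$. By multiplicative independence, the linear map $(v,m)\mapsto(\operatorname{ord}_p(a^vb^m))_p$ is injective over $\mathbb Q$, hence over $\mathbb R$.

A vanishing sum is *minimal* if no proper nonempty subsum vanishes. Every vanishing sum of nonzero integers can be partitioned into minimal ones.

We use three published results. The first is a consequence of the $p$-adic Subspace Theorem.

**Theorem E** (Evertse [E, Corollary 1]). *Fix a finite set $\mathcal P$ of primes and $k\ge2$. Let $[t]$ denote the largest positive divisor of $t$ with no prime factor in $\mathcal P$. There are only finitely many minimal vanishing sums $t_1+\dots+t_k=0$ of nonzero integers with*
$$\gcd(t_1,\dots,t_k)=1,\qquad\prod_i[t_i]\le\big(\max_i|t_i|\big)^{1/2}.$$

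**Theorem M** (Matveev [M]; see [B1, Theorem 2.2]). *Let $\rho$ be a positive rational number and let $\eta\ge\max(h(\rho),\log2)$. If $v\in\mathbb Z^s$, $m\in\mathbb Z$ and $a^vb^m\rho\ne1$, then*
$$\log|a^vb^m\rho-1|\ge-C\eta\log\Big(3+\frac{\max(|v|,|m|)}{\eta}\Big),$$
*where $C=C(a,b)$ is effective.*

The division by $\eta$ inside the logarithm is essential for Theorem 1.

**Theorem Y** (K. Yu [KY]; see [BK, Theorem 2.1]). *Fix a prime $p$ and an integer $a\ge2$. If $x\ge3$ and $\beta\notin\{0,a^x\}$ are integers, then*
$$\operatorname{ord}_p(a^x/\beta-1)\le C\max(1,\log|\beta|)\log x,$$
*where $C=C(a,p)$ is effective.*

From now on, $\mathcal P$ is the set of primes dividing $a_1\cdots a_sb$.

**Lemma 4.** *For every $k_0$ there is $C(k_0)\ge0$ with the following property. Let $z_1g_1+\dots+z_kg_k=0$ be a minimal vanishing sum with $k\le k_0$. Suppose that the $z_i$ are nonzero integers and the $g_i$ are positive integers composed of primes in $\mathcal P$. Then, for all $i,j$,*
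$$h(g_i/g_j)\le3\log|z_1\cdots z_k|+C(k_0).$$

*Proof.* Divide the terms by their greatest common divisor to obtain $t_1,\dots,t_k$. Then $[t_i]\le|z_i|$. By Theorem E,
$$\log\max|t_i|\le2\log|z_1\cdots z_k|+C(k_0),$$
where $C(k_0)$ accounts for the finitely many exceptions. Now use $g_i/g_j=(t_i/t_j)(z_j/z_i)$ and the subadditivity of $h$. ∎

## 3. Comparing two powers

### Blocks

For an integer $r\ge1$, an *$r$-sum* is a nonempty finite sum $\sum z_qb^q$ in which the *positions* $q$ are distinct nonnegative multiples of $r$ and the $z_q$ are integers with $0<|z_q|<b^r$. We use two facts.

**(F1)** An $r$-sum is nonzero. Indeed, if $q$ is its least position, it is not divisible by $b^{q+r}$.

**(F2)** If $Q$ is a multiple of $r$, the terms with position less than $Q$ have total absolute value less than $b^Q$.

Fix $u$. For each $x\in\mathbb N^s$, fix a signed expansion of $ua^x$ with $w(ua^x)$ nonzero digits. For $l\ge0$, the *cells of level $l$* are the intervals $[j2^l,(j+1)2^l)$ with $j\in\mathbb Z$. Let $N_x(l)$ be the number of these cells that contain the index of a nonzero digit of $ua^x$. Then
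$$1\le N_x(l+1)\le N_x(l)\le N_x(0)=w(ua^x). \tag{4}$$
Put $r=2^l$. Grouping the digits by cells writes $ua^x$ as an $r$-sum $\sum_qz_{x,q}b^q$ with exactly $N_x(l)$ terms.

Now suppose that $\tau\ge0$ is an integer and
$$2^{l+\tau}\le|x-y|<2^{l+\tau+1}. \tag{5}$$
Put
$$D=2^{l+\tau},\qquad A=\prod_ia_i^{\max(y_i-x_i,0)},\qquad A'=\prod_ia_i^{\max(x_i-y_i,0)}.$$
Then $A/A'=a^{y-x}$, so
$$\sum_qz_{x,q}Ab^q-\sum_qz_{y,q}A'b^q=0. \tag{6}$$
We call the summands *$x$-terms* and *$y$-terms*, and we call $q$ their position. There are $N_x(l)+N_y(l)$ terms in all.

Fix an integer $G$ with $b^G\ge2(a_1\cdots a_s)^2$, so that $A+A'\le b^{GD}$. For every multiple $Q$ of $r$, the sum of the terms of (6) with position less than $Q$ has the form
$$\kappa_Qb^Q,\qquad\kappa_Q\in\mathbb Z,\quad|\kappa_Q|<b^{GD}. \tag{7}$$
For $Q\le0$ we have $\kappa_Q=0$. For $Q>0$, the sum is minus the sum of the remaining terms, so it is divisible by $b^Q$. The bound follows from (F2). We call $\kappa_Qb^Q$ the *carry* at $Q$.

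### A bounded ratio of scales

**Proposition 5.** *There is $c>0$ such that, for every $T$, there is $l_0(T)$ with the following property. If $l\ge l_0(T)$, $0\le\tau\le T$, and (5) holds, then*
$$N_x(l)+N_y(l)\ge c\,2^\tau N_x(l+\tau).$$
*The constant $c$ is independent of $T$. Neither $c$ nor $l_0(T)$ depends on $u$.*

*Proof.* Fix an integer $\Lambda$ with $\gamma\Lambda\ge6G\log b+\gamma$, and put $L=\Lambda D$. Let $C_T=C(2^T+2)$ be the constant of Lemma 4. Choose $l_0(T)\in\mathbb N$ with $2^{l_0(T)}\log b\ge C_T$.

Let $t$ be an $x$-term, with position $q$. Let $k\ge1$ be the number of terms of (6) with position in the window $[q-L,q+L)$. We claim that
$$k\ge c'2^\tau,\qquad c'=\min\Big(1,\frac{\gamma}{4\log b}\Big). \tag{8}$$
We may assume that $k\le2^T$. By (7),
$$\kappa_{q-L}b^{q-L}+(\text{the $k$ terms in the window})-\kappa_{q+L}b^{q+L}=0.$$
Omit any zero carry, and choose a minimal vanishing subsum containing $t$. We apply Lemma 4 to this subsum. The factors $g_i$ have the form $Ab^{q'}$, $A'b^{q'}$ or $b^{q\pm L}$. The coefficients $z_i$ have absolute value less than $b^r$ for terms in the window, and less than $b^{GD}$ for carries.

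*Case 1: the subsum contains a carry.* Compare this carry with $t$. The ratio of their factors $g_i$ is $Ab^{\pm L}$, which has height at least $\gamma L$ by (3). Therefore
$$\gamma\Lambda D\le3(kr+2GD)\log b+C_T.$$
By the choice of $\Lambda$,
$$\gamma D\le3kr\log b+C_T. \tag{9}$$

*Case 2: the subsum contains no carry.* By (F1), it contains a $y$-term. Compare that term with $t$. The ratio of their factors $g_i$ is $a^{y-x}b^m$ for some integer $m$, and has height at least $\gamma D$. Lemma 4 again gives (9).

Since $C_T\le r\log b\le kr\log b$, inequality (9) gives $\gamma D\le4kr\log b$. This proves (8).

Finally, choose one $x$-term in each of the $N_x(l+\tau)$ occupied cells of level $l+\tau$. These cells have length $D$, so any term of (6) lies in at most $2\Lambda+1$ of the corresponding windows. Summing (8) over the windows proves the proposition with $c=c'/(2\Lambda+1)$. ∎

### An arbitrary ratio of scales

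If $e$ is the largest position in an $r$-sum, define the *depth* of its term at position $q$ to be $1+(e-q)/r$.

**Lemma 6.** *There are effective constants $c_1>0$ and $C_1\ge3$ with the following property. Let $B,B'$ be $r$-sums with $a^vB=B'$, where $d=|v|\ge2r$. For $0<\lambda\le c_1$, the number of distinct depths at most $\lambda d/r$ that occur in $B$ or $B'$ is at least*
$$\frac{\log(\lambda d/r)}{\log(C_1\log(d/r))}.$$

*Proof.* Put $c_1=\gamma/(2\log b)$. Let $1=\Delta_1<\dots<\Delta_k$ be the depths that occur in $B$ or $B'$. We first prove that
$$\Delta_i\le c_1d/r\quad\Longrightarrow\quad i<k\ \text{ and }\ \Delta_{i+1}\le C_1\log(d/r)\,\Delta_i. \tag{10}$$

Let $e,e'$ be the largest positions in $B,B'$. Let $B_0,B_0'$ be the sums of their terms of depth at most $\Delta_i$. By (F1) and (F2),
$$B_0=\beta b^{e-(\Delta_i-1)r},\qquad B_0'=\beta'b^{e'-(\Delta_i-1)r},$$
where $\beta,\beta'$ are nonzero integers of absolute value less than $b^{\Delta_ir}$. Put
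$$\eta=\Delta_ir\log b,\qquad m=e-e',\qquad\xi=\frac{a^vB_0}{B_0'}=a^vb^m\frac{\beta}{\beta'}.$$
We have $h(\beta/\beta')\le\eta<\gamma d\le h(a^vb^m)$, so $\xi\ne1$. Hence some term of $B$ or $B'$ was omitted, and $i<k$.

Let $f=\Delta_{i+1}-\Delta_i-1$. If $f=0$, then $\Delta_{i+1}\le2\Delta_i$ and (10) holds. Suppose that $f\ge1$. By (F2),
$$B=B_0(1+\theta),\qquad B'=B_0'(1+\theta'),\qquad|\theta|,|\theta'|\le b^{-fr}\le\tfrac12.$$
Thus $\xi=(1+\theta')/(1+\theta)$, which gives
$$\tfrac13\le\xi\le3,\qquad|\xi-1|\le4b^{-fr}.$$
In particular $\beta/\beta'>0$, and $|m|\log b\le|\log a^v|+\eta+\log3\ll d$. Theorem M now yields
$$fr\log b\le\log4+O\big(\eta\log(3+d/\eta)\big)\ll\Delta_ir\log(d/r).$$
This proves (10) for a suitable $C_1$.

Let $j$ be the number of depths at most $\lambda d/r$. By (10), $\Delta_{j+1}$ exists and
$$\lambda d/r<\Delta_{j+1}\le(C_1\log(d/r))^j.$$
Taking logarithms finishes the proof. ∎

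**Proposition 7.** *There is an effective $c>0$, independent of $u$, such that if $l\ge0$, $\tau\ge2$, and (5) holds, then*
$$N_x(l)+N_y(l)\ge c\,\frac{\tau}{\log\tau}\,N_x\big(l+\tau+\lceil\log_2\tau\rceil\big).$$

*Proof.* Order the terms of (6) by position. Split them into *clusters* by cutting wherever consecutive positions $q<q'$ differ by more than $GD$.

At such a cut, $q'\ge q+r+GD$, because $q$, $q'$ and $GD$ are multiples of $r$. Also $\kappa_{q+r}b^{q+r}=\kappa_{q'}b^{q'}$. Thus $b^{GD}$ divides $\kappa_{q+r}$, and (7) forces $\kappa_{q+r}=0$. It follows that every cluster sums to zero.

Consider a cluster with $k$ terms. By (F1), it contains both $x$-terms and $y$-terms. It therefore gives an equation $a^{y-x}B=B'$ between $r$-sums. Since $2^\tau\le|x-y|/r<2^{\tau+1}$, Lemma 6 and the trivial bound $k\ge1$ give
$$k\gg\tau/\log\tau.$$

The positions in the cluster lie in an interval of length at most $kGD$. Cells of level $l+\tau+\lceil\log_2\tau\rceil$ have length at least $\tau D$. So the number of these cells that the cluster meets is at most
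$$2+\frac{kG}{\tau}\ll\frac{k\log\tau}{\tau}.$$
Summing over the clusters proves the proposition. ∎

## 4. Induction on scales

Let $c_0$ be half the smaller of the constants in Propositions 5 and 7. Given an integer $T\ge2$, define
$$(\phi_\tau,j_\tau)=\begin{cases}(c_02^\tau,\ \tau)&\text{if }0\le\tau\le T,\\[2pt](c_0\tau/\log\tau,\ \tau+\lceil\log_2\tau\rceil)&\text{if }\tau>T.\end{cases}$$
Say that $x$ is *$\tau$-rich at level $l$* if
$$N_x(l)\ge\phi_\tau N_x(l+j_\tau).$$
Condition (5) is symmetric, so we may name the two points so that $N_x(l)\ge N_y(l)$. The two propositions then give the following.

**(∗)** *If $l\ge l_0(T)$ and (5) holds, then $x$ or $y$ is $\tau$-rich at level $l$.*

A set is *$R$-separated* if its distinct points are at distance at least $R$.

**Lemma 8.** *Let $0\le K\le\tau\le j$ be integers. Suppose that $F\subset\mathbb Z^s$ is $2^l$-separated and that no distance between its points lies in $[2^{l+K},2^{l+\tau})$. Then $F$ can be partitioned into at most $2^{s(K+1+j-\tau)}$ sets, each $2^{l+j}$-separated.*

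*Proof.* The points of $F$ in a half-open dyadic cube of side $2^{l+\tau}$ have mutual distances less than $2^{l+\tau}$, hence less than $2^{l+K}$. Since they are $2^l$-separated, there are at most $2^{sK}$ of them. A dyadic cube of side $2^{l+j}$ therefore contains at most $2^{s(K+j-\tau)}$ points of $F$.

Number the points within each of these larger cubes. Colour each point by its number together with the class in $(\mathbb Z/2\mathbb Z)^s$ of the index of its cube. Each colour class is $2^{l+j}$-separated. ∎

Fix $\sigma>s$ and a finite set $I\subset\mathbb N^s$. Define
$$S_l=\max\Big\{\sum_{x\in E}N_x(l)^{-\sigma}:E\subset I\text{ is }2^l\text{-separated}\Big\}.$$
Splitting $I$ into residue classes modulo $2^l$ and using (4), we get
$$\sum_{x\in I}w(ua^x)^{-\sigma}\le2^{sl}S_l. \tag{11}$$

**Lemma 9.** *Let $1\le K\le U$ be integers and put $M=2^{s(K+1)}$. For $l\ge l_0(T)$,*
$$S_l\le MS_{l+U}+M\sum_{K\le\tau<U}2^{s(j_\tau-\tau)}\phi_\tau^{-\sigma}S_{l+j_\tau}. \tag{12}$$

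*Proof.* Let $E\subset I$ be $2^l$-separated. For $\tau\ge K$, let $F_\tau$ be the set of points of $E$ that are not $\tau'$-rich at level $l$ for any $\tau'$ with $K\le\tau'<\tau$. By (∗), no distance within $F_\tau$ lies in $[2^{l+K},2^{l+\tau})$.

Put $E_\tau=F_\tau\setminus F_{\tau+1}$. Then $E$ is the disjoint union of $F_U$ and the sets $E_\tau$ with $K\le\tau<U$.

Every point of $E_\tau$ is $\tau$-rich. Lemma 8 with $j=j_\tau$ gives
$$\sum_{x\in E_\tau}N_x(l)^{-\sigma}\le\phi_\tau^{-\sigma}\sum_{x\in E_\tau}N_x(l+j_\tau)^{-\sigma}\le M2^{s(j_\tau-\tau)}\phi_\tau^{-\sigma}S_{l+j_\tau}.$$
For $F_U$, use $N_x(l)\ge N_x(l+U)$ and Lemma 8 with $\tau=j=U$. Its contribution is at most $MS_{l+U}$. Adding these bounds proves (12). ∎

Because $\sigma>s$, we can fix $K\ge1$ so large that, with $M=2^{s(K+1)}$,
$$M\sum_{\tau\ge K}(c_02^\tau)^{-\sigma}\le\frac14. \tag{13}$$
This choice does not depend on $T$, $I$ or $u$.

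### Proof of Theorem 1

Let $\sigma>s+1$. Then $\sum_\tau\tau^{s-\sigma}(\log\tau)^\sigma$ converges, so we can choose $T>K$ with
$$M\sum_{\tau>T}(2\tau)^s\Big(\frac{c_0\tau}{\log\tau}\Big)^{-\sigma}\le\frac14. \tag{14}$$
Write $l_0=l_0(T)$ and $S=\sup_{l\ge l_0}S_l$. This supremum is finite, since $S\le\#I$.

Choose $U\ge K$ so that $2^U$ exceeds the diameter of $I$. Then $S_{l+U}\le1$. Also $2^{j_\tau-\tau}$ equals 1 for $\tau\le T$ and is at most $2\tau$ for $\tau>T$. Hence (12), (13) and (14) give
$$S\le M+\tfrac12S.$$
Thus $S\le2M$, and (11) yields
$$\sum_{x\in I}w(ua^x)^{-\sigma}\le2^{sl_0+1}M.$$
The right side is independent of $u$ and of the finite set $I$. ∎

### Proof of Theorem 2

Put $\delta=\varepsilon/2$ and $\sigma=s+\delta$, and take $K,M$ as in (13). Choose $T>K$ with $M2^{-\delta T}\le\frac12$, and write $l_0=l_0(T)$. Let $I$ be as in the theorem, and let $J\ge0$ be the least integer with $2^J\ge H$. We claim that
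$$S_l\le2^{sT}2^{\delta\max(J-l,0)}\qquad(l\ge l_0). \tag{15}$$

If $l\ge J-T$, a $2^l$-separated subset of $I$ has at most $2^{sT}$ points, so (15) holds.

For $l_0\le l<J-T$ we use downward induction. Apply (12) with $U=T$. Only indices $\tau<T$ occur, and for these $j_\tau=\tau\ge1$. By the induction hypothesis and (13),
$$S_l\le2^{sT}2^{\delta(J-l)}\Big(M2^{-\delta T}+\frac14\Big)\le2^{sT}2^{\delta(J-l)}.$$
This proves (15).

By (11) and (15),
$$\sum_{x\in I}w(ua^x)^{-s-\delta}\le2^{s(l_0+T)}(2H)^\delta.$$
The number of $x\in I$ with $w(ua^x)\le n$ is therefore $O_\varepsilon(n^{s+\delta}H^\delta)$. For $n\le H$ this is $O_\varepsilon(n^sH^\varepsilon)$. For $n>H$ the theorem follows from $\#I=H^s$. ∎

**Remark (an effective polynomial bound).** One can avoid Theorem E at the cost of a larger exponent. Choose $K\ge3$ so that $c_0\tau/\log\tau\ge2$ for all $\tau\ge K$, and take $T=K-1$. The proof of Lemma 9 then uses only Proposition 7, so (12) holds for every $l\ge0$. Inequality (14) holds for a sufficiently large, computable $\sigma$. The proof of Theorem 1 now gives $\sum_xw(ua^x)^{-\sigma}\le2M$. In particular, $P(n)\le2Mn^\sigma$ with $M$ and $\sigma$ effective.

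## 5. Proof of Theorem 3

Let $p$ be a prime dividing $b$ but not $a$. Its existence implies that $a$ and $b$ are multiplicatively independent. Let $x\ge3$ and $n=w(a^x)$, and write
$$a^x=\sum_{i=1}^n\omega_ib^{e_i},\qquad e_1<\dots<e_n,\qquad0<|\omega_i|<b.$$
Since $p\nmid a$, we have $e_1=0$. Put $\lambda=\min\big(c_1,\frac{\log a}{2\log b}\big)$. Since $a^x<b^{e_n+1}$, we have $e_n+1>2\lambda x$.

Call an index $i$ *low* if $e_i+1\le\lambda x$, and *high* if $e_n-e_i+1\le\lambda x$. No index is both low and high, and the index $n$ is not low.

*High indices.* Apply Lemma 6 with $r=1$, $v=x$, $B=1$, and $B'$ the displayed expansion. The depths that occur are exactly the numbers $e_n-e_i+1$. So the number of high indices is at least
$$\frac{\log(\lambda x)}{\log(C_1\log x)}.$$

*Low indices.* For $1\le i<n$, let $\beta_i=\sum_{j\le i}\omega_jb^{e_j}$. The integer $a^x-\beta_i$ is nonzero by (F1) and is divisible by $p^{e_{i+1}}$. In particular $p\nmid\beta_i$. Also $|\beta_i|<b^{e_i+1}$. Theorem Y gives
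$$e_{i+1}\le\operatorname{ord}_p(a^x/\beta_i-1)\ll(e_i+1)\log x.$$
By induction, $e_{i+1}+1\le(C_2\log x)^i$ for $0\le i<n$, with an effective $C_2\ge C_1$. If $j$ is the number of low indices, then $j<n$ and
$$\lambda x<e_{j+1}+1\le(C_2\log x)^j.$$

Adding the two counts gives
$$n\ge\frac{2\log(\lambda x)}{\log\log x+\log C_2}.$$
For $x$ beyond an effective bound, the right side is at least $2\log x/(\log\log x+\log C_2+1)$. ∎
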